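\documentclass[a4paper,11pt,leqno]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Var}{\mathrm{Var}}
\addtocounter{section}{-1}

\title{\large\textbf{A QUASI-POLYNOMIAL BOUND ON THE CORRELATION LENGTH FOR LEVEL SET PERCOLATION OF THE GAUSSIAN FREE FIELD}}
\author{Claude}
\date{Autonomous unpublished manuscript}

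\begin{document}
\maketitle

\begin{abstract}
We study the level sets of the Gaussian free field on $\Z^d$, $d\ge3$, at distance $\eps$ from the critical level $h_*$. We show that off-critical behavior sets in before the scale $\exp(C\log^2(1/\eps))$. Beyond this scale, connection probabilities at level $h_*+\eps$ decay stretched exponentially, and the level set at $h_*-\eps$ percolates in slabs of this thickness. The proof does not use the known sharpness of the transition. Its main step is a sharp threshold inequality which gains a constant factor on each of a sequence of scales.
\end{abstract}

\section{Introduction}

This article is about the length scale at which a strongly correlated percolation model stops looking critical. Let $\varphi=(\varphi_x)_{x\in\Z^d}$, $d\ge3$, be the Gaussian free field, the centered Gaussian field whose covariance is the Green function of simple random walk. We set
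\begin{equation}
E^{\ge h}=\{x\in\Z^d;\ \varphi_x\ge h\},\qquad h_*=\inf\{h\in\mathbb R;\ \PP[0\lr\infty\text{ in }E^{\ge h}]=0\}.
\end{equation}
One knows that $0<h_*<\infty$, see \cite{BLM,RS,DPR1}. Rodriguez \cite{R} proved that the two-sided level sets of $\varphi$, and the level sets of the occupation times of random interlacements, have a subcritical regime with fast decay of connectivity. He asked whether this decay extends all the way to the critical point.

For $E^{\ge h}$, the corresponding question was answered by Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS}, and for the vacant set of interlacements in \cite{DGRST}. The decay rates at a fixed level $h\ne h_*$ were then studied in \cite{GRS}. These results are qualitative as $h\to h_*$: they do not say how large a box must be before the decay is visible. This size is the correlation length, and it is predicted to be a power of $|h-h_*|$, see \cite{W}. Such a law is known for the free field on the cable system in dimension three \cite{DPR2}, where exact formulas are available. On $\Z^d$ we know of no explicit upper bound. Even for Bernoulli percolation in dimension three, the best published bound known to us is $\exp(C|p-p_c|^{-2})$, due to Duminil-Copin, Kozma and Tassion \cite{DKT}.

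\bigskip

Our main result is the following. Write $B_R=[-R,R]^d\cap\Z^d$ and $\mathbb S_M=\Z^2\times([-M,M]\cap\Z)^{d-2}$. We prove in Theorem \ref{T:main} that there is $C_0=C_0(d)$ such that, with
\begin{equation}\label{xi}
\xi(\eps)=\exp\big(C_0\log^2(1/\eps)\big),
\end{equation}
one has, for all $0<\eps\le\frac12$ and $R\ge\xi(\eps)$,
\begin{align}
&\PP\big[0\lr B_R^c\text{ in }E^{\ge h_*+\eps}\big]\le\exp(-R^{1/30}),\label{sub}\\
&\PP\big[B_R\lr\infty\text{ in }E^{\ge h_*-\eps}\cap\mathbb S_{\xi(\eps)}\big]\ge1-\exp(-R^{1/30}).\label{super}
\end{align}
Thus the probability of crossing the annulus $B_{2R}\setminus B_R$ passes from almost $1$ to almost $0$ within distance $\exp(-c\sqrt{\log R})$ of $h_*$. Also, the critical level of the slab $\mathbb S_M$ lies within $\exp(-c\sqrt{\log M})$ of $h_*$ for large $M$. We do not use \cite{DGRS} beyond a decomposition of the field, so we obtain a new proof of subcritical sharpness and of percolation in slabs. Through the isomorphism theorem, \eqref{sub} and \eqref{super} give estimates for the occupation time level sets of \cite{R} which are uniform in the intensity, see Corollary \ref{C:RI}.

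The bound \eqref{xi} falls short of the predicted power law by the square on the logarithm. We also do not decide whether $E^{\ge h_*}$ percolates. The recent proofs that critical Bernoulli percolation has no infinite cluster rest on the Kozma--Nitzan inequality \cite{KN,G}. That inequality is known for independent and random-cluster models \cite{JLS}, but not for level sets, and it plays no role here.

\bigskip

Here is an outline of the argument. At the price of changing the level by $\eps$, we replace $\varphi$ by a field with range $r$, a power of $1/\eps$. We then add independent bonds of length of order $r$, with a density $1/k$, where $k$ is again a power of $1/\eps$. These bonds are removed at the end by an interpolation in the style of Aizenman and Grimmett \cite{AG}. The difficulty is that standard arguments connect two points at distance $w$ at a cost polynomial in $w$. We need every cost to be polynomial in $k$ \emph{only}, at all scales $w$ under consideration.

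Suppose that the model is not clearly subcritical at a scale $n$. We first show that, after a small increase of the parameter, two points at distance $w$ are connected locally with probability $k^{-C}$, see Proposition \ref{P:two}. The reason is that a long cluster would otherwise meet many different clusters of an independent copy, and the expected logarithm of its volume would grow too fast in the parameter. Next, \emph{every} long cluster has density at least $k^{-C}$, see Proposition \ref{P:dense}. This step adapts a sprinkling argument of Hutchcroft \cite{H} and of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}.

These two facts give two-arm estimates in annuli of aspect ratio $k^C$, see Proposition \ref{P:arms}. They are in the tradition of Aizenman, Kesten and Newman \cite{AKN}, Cerf \cite{C} and Easo and Hutchcroft \cite{EH}. We also need an estimate in which the inner box is deleted. It holds as long as the finite-size criterion we are aiming for \emph{fails}, because this failure lets us disconnect a box at cost $k^{-C}$.

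Finally, a two-arm estimate forces the spectral sample of a crossing event to branch. The observation that spectral weight is controlled by arm events in annuli comes from the work of Garban, Pete and Schramm \cite{GPS} in the plane. In our setting each annulus improves the Poincar\'e inequality by a factor $4/3$, see Lemma \ref{L:spec}. After $C\log k$ annuli of aspect ratio $k^C$, the threshold is sharper than the available sprinkling, and the criterion must hold. This accounts for the form of \eqref{xi}.

\medskip

Section \ref{S:not} sets up the auxiliary graph and some general inequalities. Section \ref{S:conn} contains the bounds on connection probabilities and volumes, Section \ref{S:arms} the two-arm estimates, and Section \ref{S:crit} the finite-size criterion. In Section \ref{S:GFF} we return to the free field and prove \eqref{sub} and \eqref{super}.

\medskip

Throughout, $c$ and $C$ are positive constants that depend only on $d$ and may vary between occurrences. The constants $C_0,C_1,\dots$ are fixed positive integers, also depending only on $d$.

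\section{Notation and useful results}\label{S:not}

We write $|x|$ for the $\ell^\infty$-norm, $B(x,R)=x+B_R$, and $A^{+\rho}$ for the set of vertices within $\ell^\infty$-distance $\rho$ of $A$. A $*$-path in $L\Z^d$ is a path whose steps have $\ell^\infty$-length $L$. We will use the usual Peierls estimate in the following form. There is $\eta=\eta(d)>0$ such that, if a random subset of $\Z^d$ contains each site with probability at most $\eta$, and sites at mutual distances larger than $20$ are independent, then
\begin{equation}\label{peierls}
\text{it contains a $*$-path from a given site to distance $m\ge1$ with probability at most $e^{-2m}$.}
\end{equation}

We decompose the field as in \cite{DGRS}. Let $p_j$ be the $j$-step distribution of simple random walk. Let $W_{j,e}$, for $j\ge0$ and $e$ an edge of $\Z^d$, be independent standard Gaussian variables, and set
\[
\psi^j_x=\frac1{\sqrt{2d}}\sum_yp_j(x-y)\sum_{e\ni y}W_{j,e},\qquad\varphi^r=\sum_{j<r}\psi^j .
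\]
The covariance of $\psi^j$ is $p_{2j}+p_{2j+1}$, so we may take $\varphi=\sum_j\psi^j$. The variable $\varphi^r_x$ is an increasing function of the $W_{j,e}$ with $j<r$ and $e\subset B(x,r)$. The field $\varphi-\varphi^r$ is independent of $\varphi^r$, and
\begin{equation}\label{tail}
\Var(\varphi^{r'}_x-\varphi^r_x)\le\sum_{m\ge2r}p_m(0)\le Cr^{-1/2},\qquad\text{for }r<r'\le\infty .
\end{equation}

Fix $r\ge1$ and let $\ell=2r+2$. For $h\in\mathbb R$ and $0\le t\le\frac12$, the \emph{auxiliary graph} with law $P_{h,t}$ has vertex set $\Z^d$ and two kinds of bonds:
\begin{itemize}
\item[--] a \emph{short bond} joins nearest neighbors $x,y$ if $\varphi^r_x\ge h$ and $\varphi^r_y\ge h$;
\item[--] a \emph{long bond} joins each pair $x,y$ with $1\le|x-y|\le\ell$, independently, with probability $t$.
\end{itemize}
In Sections \ref{S:not}--\ref{S:crit} all connections refer to this graph. We write $\cC_D(x)$ for the cluster of $x$ in the graph restricted to $D$. A path to $B(x,R)^c$ is always stopped when it first leaves the box.

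The \emph{coordinates} are the $W_{j,e}$ with $j<r$ and the indicators of the long bonds. Each one is \emph{located} at an endpoint of its edge or bond, chosen by a fixed rule. We identify a subset of $\Z^d$ with the set of coordinates located in it. Note that
\begin{equation}\label{local}
\text{a bond depends only on coordinates within distance $\ell$ of both its endpoints.}
\end{equation}
The bonds are increasing functions of independent coordinates, so the Harris inequality applies. The law $P_{h,t}$ is invariant under the symmetries of $\Z^d$. Reflecting in the hyperplane $\{x_1=a\}$ therefore gives
\begin{equation}\label{reflect}
P_{h,t}[0\lr2ae_1\text{ in }B_{R+2|a|}]\ge P_{h,t}[0\lr v\text{ in }B_R]^2,\qquad\text{if }v_1=a.
\end{equation}

Below, $f$ is always a function of finitely many bonds. For a set $U$ of coordinates, $f^{(U)}$ is the value of $f$ after resampling $U$. We put
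\[
\Inf_i(f)=E|f-f^{(i)}|,\qquad I_U(f)=\sum_{i\in U}\Inf_i(f),
\]
so that $E|f-f^{(U)}|\le I_U(f)$. We write $I(f)$ for the sum over all coordinates, and $I_W(f)$ for the sum over the Gaussian ones. For a pair $b$ of vertices, $f^b$ is the value of $f$ after adding a bond at $b$.

\begin{lemma}\label{L:russo}
For increasing $f$, with the sum running over all possible long bonds,
\[
I_W(f)\le-Cr\,\partial_hE_{h,t}[f],\qquad I(f)-I_W(f)\le\partial_tE_{h,t}[f]=\frac1{1-t}\sum_bE_{h,t}[f^b-f].
\]
\end{lemma}

\begin{proof}
The second statement is Russo's formula. For the first, adding $a$ to every Gaussian coordinate adds $\sqrt{2d}\,ra$ to $\varphi^r$. Hence $-\partial_hE[f]=(\sqrt{2d}\,r)^{-1}\sum_{j,e}E[W_{j,e}f]$. If $Z,Z'$ are independent standard Gaussian variables and $F$ is bounded and non-decreasing, then $E|F(Z)-F(Z')|\le CE[ZF(Z)]$. Indeed, for $F=1_{[a,\infty)}$ this says that $P[Z<a]P[Z\ge a]\le Ce^{-a^2/2}$, and both sides are additive over the level sets of $F$. Apply this to each coordinate, given the others.
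\end{proof}

The next lemma bounds the effect of a local modification by influences. Its first part is a version of the gluing argument in \cite{C}.

\begin{lemma}\label{L:force}
Let $f,f^+,f^-$ be increasing, and let $G$ be an event of positive probability which depends only on the coordinates in $U$.
\begin{itemize}
\item[i)] If $G$ is increasing and $f^+=f$ on $G$, then $E[f^+-f]\le I_U(f)/P[G]$.
\item[ii)] If $G$ is decreasing and $f\le f^-+a$ on $G$, then $E[f-f^-]\le I_U(f)/P[G]+a$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $f^{(U)}$ is independent of $G$, we have $|E[f1_G]-E[f]P[G]|\le I_U(f)$. In case i), the Harris inequality gives $E[f^+]P[G]\le E[f^+1_G]=E[f1_G]$. In case ii), it gives $E[f^-]P[G]\ge E[f^-1_G]\ge E[f1_G]-aP[G]$.
\end{proof}

Given a set $A$, call a bond \emph{$A$-remote} if at least one of its endpoints lies outside $A^{+\ell}$.

\begin{lemma}\label{L:remote} $(x\in A\subset D\subset\subset\Z^d)$
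\begin{itemize}
\item[i)] The family of $A$-remote bonds is independent of the event $\{\cC_D(x)=A\}$.
\item[ii)] Any path from a vertex $v\notin A$ to $A$ has an initial piece, possibly of length zero, which consists of $A$-remote bonds, avoids $A$, and ends in $A^{+\ell}$.
\end{itemize}
\end{lemma}

\begin{proof}
The event in i) is determined by the long bonds with an endpoint in $A$ and by the $W_{j,e}$ with $e\subset A^{+(r+1)}$. A remote long bond has no endpoint in $A$. A remote short bond depends on variables $W_{j,e}$ with $e$ at distance at least $\ell-r=r+2$ from $A$. For ii), stop the path at its first visit to $A^{+\ell}$.
\end{proof}

\section{Connection probabilities and volumes of clusters}\label{S:conn}

In Sections \ref{S:conn}--\ref{S:crit} we fix a level $h$ and integers $k,n$, with $k$ large enough in terms of $d$, and assume that
\begin{equation}\label{H}
r\le k,\qquad k^{20}\le n\le e^k,\qquad P_{h,0}[0\lr B_n^c]\ge n^{-d-1}.
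\end{equation}
We set $\delta=1/k$ and $P_s=P_{h-s,s}$ for $0\le s\le6\delta$. These laws are increasing in $s$. By Lemma \ref{L:russo}, every increasing $f$ satisfies
\begin{equation}\label{deriv}
I(f)\le Ck\,\partial_sE_s[f],\qquad\sum_bE_s[f^b-f]\le\partial_sE_s[f].
\end{equation}

The first step is standard. It uses the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}, in the form given for product spaces in \cite{DRT}: if a randomized algorithm determines a $\{0,1\}$-valued function $f$ of finitely many independent coordinates, and reveals each coordinate with probability at most $\rho$, then $\Var(f)\le\rho I(f)$.

\begin{lemma}\label{L:arm}
With $\theta=k^{-d-5}$, one has $P_\delta[0\lr B_{\sqrt n}^c]\ge\theta$.
\end{lemma}

\begin{proof}
Suppose not, and let $\pi_s=P_s[0\lr B_n^c]$ for $s\le\delta$. Choose $j$ uniformly in $\{0,\dots,n-\ell\}$ and explore the clusters in $B_n$ of the shell $B_{j+\ell}\setminus B_j$, revealing the coordinates within distance $\ell$ of each vertex found. This decides whether $0\lr B_n^c$. A coordinate located at $z$ is revealed only if the shell is within distance $\sqrt n+\ell$ of $z$, or some $x\in B(z,\ell)$ is connected to $B(x,\sqrt n)^c$. This has probability at most $Cn^{-1/2}+C\ell^d\theta\le Ck^{-5}$. By \eqref{deriv}, $\pi_s(1-\pi_s)\le Ck^{-4}\partial_s\pi_s$. Since $\pi_s\le\frac12$, we get $\pi_\delta\ge n^{-d-1}e^{ck^3}>1$, which is absurd.
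\end{proof}

The point of the next proposition is that the lower bound does not depend on $w$.

\begin{proposition}\label{P:two} $(3\delta\le s\le6\delta,\ 1\le w\le n^{1/3})$

\noindent There is $C_1\ge2$ such that
\begin{equation}
P_s[x\lr y\text{ in }B(x,k^{C_1}w)]\ge k^{-C_1},\qquad\text{whenever }|x-y|\le w.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $w$ is an integer, and by monotonicity it suffices to treat $P_{3\delta}$. Let $\Delta=w+\ell\le\sqrt n$ and $M=k^2\theta^{-2}$.

\medskip
\noindent\emph{Step 1: choice of a parameter and a box.} The function $\Theta(s,L)=E_s[\log|\cC_{B_L}(0)|]$ is non-decreasing in both arguments, and at most $Ck$ for $L\le2(M+1)\Delta$. Choose $s$ uniformly in $[\delta,2\delta]$ and $L$ uniformly in $\{4\Delta,6\Delta,\dots,2(M+1)\Delta\}$. Markov's inequality shows that some pair $(s,L)$ satisfies
\begin{equation}\label{goodpair}
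\partial_s\Theta(s,L)\le Ck^2,\qquad\Theta(s,L)-\Theta(s,L-2\Delta)\le\theta^2/10 .
\end{equation}
Fix this pair. Write $\cC=\cC_{B_L}(0)$, $X=|\cC|$, $Y=|\cC_{B_{L-2\Delta}}(0)|$ and $\mathcal L=\{\cC\not\subset B_\Delta\}$. Then $P_s[\mathcal L]\ge\theta$ and $P_s[X>2Y]\le\theta^2/4$. If $(\mathcal L',Y')$ is an independent copy of $(\mathcal L,Y)$, symmetry gives $P[\mathcal L\cap\mathcal L',\,Y'\ge Y]\ge\theta^2/2$. Hence
\begin{equation}\label{compare}
P[\mathcal L,\ Y'\ge X/2]\ge\theta^2/4 .
\end{equation}

\noindent\emph{Step 2: many displacements are likely.} Define
\[
\tau(a)=\max_{v:\,v_1=a}P_s[0\lr v\text{ in }B_{2L}],\qquad\Sigma=\sum_{|a|\le4\Delta}\tau(a).
\]
We claim that
\begin{equation}\label{Sigma}
\Sigma\ge k^{-C}\Delta .
\end{equation}
On $\mathcal L$, the cluster $\cC$ contains a set $\Gamma\subset B_{2\Delta}$ of at least $\Delta/\ell$ points whose $i$-th coordinates are distinct, for some $i$. We choose $\Gamma$ as a function of $\cC$. Let $y_1,\dots,y_m$ be independent and uniform in $\Gamma$, where $m=k^3\theta^{-2}$. By Lemma \ref{L:remote} i), we can construct a second configuration with law $P_s$, independent of $\cC$ and of the $y_j$, which has the same $\cC$-remote bonds as the first. Let $\cC'_j$ be the cluster of $y_j$ in $B_L$ in this second configuration.

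Call $j$ \emph{useful} if $|\cC'_j|\ge X/2$ and $\cC_j'$ contains no $y_{j'}$ with $j'\ne j$. Let $N$ be the number of useful indices, with $N=0$ outside $\mathcal L$. Since $B(y_j,L-2\Delta)\subset B_L$, the law of $|\cC'_j|$ given $\cC$ dominates that of $Y$. Since $B_L\subset B(y_j,2L)$, the probability that $y_{j'}\in\cC'_j$ given $\cC$ is at most $\Sigma/|\Gamma|$. With \eqref{compare} we obtain
\begin{equation}\label{EN}
E[N]\ge m\big(\theta^2/4-m\ell\Sigma/\Delta\big).
\end{equation}

On the other hand, each $y\in B_L\cap\cC^{+\ell}\setminus\cC$ can be joined to $\cC$ by a long bond. By \eqref{deriv} and $\log(1+u)\ge\frac12(u\wedge1)$,
\[
\partial_s\Theta(s,L)\ge\frac12E_s\Big[\sum_{y\in B_L\cap\cC^{+\ell}\setminus\cC}\frac{|\cC_{B_L}(y)|}X\wedge1\Big].
\]
The sum is at least $\sum_D(|D|/X)\wedge1$, where $D$ runs over the clusters of $\cC$-remote bonds in $B_L\setminus\cC$ that meet $\cC^{+\ell}$. By Lemma \ref{L:remote} ii), every vertex of $\cC'_j\setminus\cC$ belongs to such a $D$, and $D\subset\cC'_j$. The useful clusters are disjoint and $u\mapsto u\wedge1$ is subadditive. So the sum is at least
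\[
\sum_{j\text{ useful}}\frac{|\cC'_j\setminus\cC|}X\wedge1\ \ge\sum_{j\text{ useful}}\Big(\frac12-\frac{|\cC'_j\cap\cC|}X\Big)\ge\frac N2-1 .
\]
By \eqref{goodpair}, $E[N]\le Ck^2$. As $m\theta^2=k^3$, \eqref{EN} forces $m\ell\Sigma/\Delta\ge\theta^2/8$, which is \eqref{Sigma}.

\medskip
\noindent\emph{Step 3: all displacements are likely.} Let $u=(0,2a_2,\dots,2a_d)$ with $|a_i|\le4\Delta$. By \eqref{reflect} and the Harris inequality, $P_s[0\lr u\text{ in }B_{6L}]\ge\prod_{i\ge2}\tau(a_i)^2$. Summing, and using Cauchy--Schwarz and \eqref{Sigma}, we get
\begin{equation}\label{slice}
\sum_{u\in B_{8\Delta},\,u_1=0}P_s[0\lr u\text{ in }B_{6L}]\ge k^{-C}\Delta^{d-1}.
\end{equation}
Now let $\hat\cC=\cC_{B_{7L}}(0)$, sampled under $P_s$. For $v\in B_{7L}$ we have
\begin{equation}\label{conv}
P_{3\delta}[0\lr v\text{ in }B_{7L}]\ge\delta\,E_s\big[q_v(\hat\cC)\big],\qquad\text{where }q_v(A)=P_s[v\lr A\text{ in }B_{7L}].
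\end{equation}
Indeed, by Lemma \ref{L:remote}, given $\hat\cC$, the vertex $v$ is connected to $\hat\cC^{+\ell}$ in $B_{7L}$ with probability at least $q_v(\hat\cC)$. An independent layer of long bonds of density $\delta$ then completes the connection with probability at least $\delta$, and the resulting graph is dominated by $P_{3\delta}$.

Fix an integer $0\le a\le\Delta$. With probability at least $\theta/(2d)$, the set $\hat\cC$ contains a point $y\in B_{2\Delta}$ with $a\le y_1\le a+\ell$. In this case $q_{y+u}(\hat\cC)\ge P_s[0\lr u\text{ in }B_{6L}]$. We sum \eqref{conv} over the at most $C\ell\Delta^{d-1}$ points $v\in B_{10\Delta}$ with $a\le v_1\le a+\ell$, and use \eqref{slice}. It follows that one of them satisfies $P_{3\delta}[0\lr v\text{ in }B_{7L}]\ge k^{-C}$. At the cost of one long bond, we may assume $v_1=a$. By \eqref{reflect}, $P_{3\delta}[0\lr2ae_1\text{ in }B_{8L}]\ge k^{-C}$. Any point of $B_w$ is reached from $0$ by $d$ steps of this type and at most one more long bond, inside $B_{9L}$. Since $9L\le k^Cw$, the Harris inequality concludes the proof.
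\end{proof}

We now show that thin long clusters are extremely unlikely. The two-sided count of contacts in the proof follows \cite{H} and Section 2 of \cite{DERST}, with randomly marked vertices in the role of infinity.

\begin{proposition}\label{P:dense} $(4\delta\le s\le6\delta,\ C_2=2C_1+8,\ k^{C_2}\le w\le n^{1/3})$
\begin{equation}
P_s\big[0\lr B_w^c,\ |\cC_{B_{2w}}(0)|\le(k^{-C_2}w)^d\big]\le e^{-k^3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the event in question, $\Lambda=B_{2w}$, $\cC=\cC_\Lambda(0)$, $\rho=\lceil k^{-C_2}w\rceil$ and $\rho'=k^{C_1}\rho$. Write the graph as $\omega^-\cup\zeta$, where $\omega^-$ has law $P_{h-s,3\delta}$ and $\zeta$ is an independent layer of long bonds, of density at least $\delta$. Proposition \ref{P:two} applies to $\omega^-$, which dominates $P_{3\delta}$. Mark each vertex independently with probability $1/(2\rho^d)$, and let $\cG$ be the set of marked vertices. Let $\cG^*$ be the set of vertices connected to $\cG$ by $\omega^-$ in $\Lambda$. We bound the probability of
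\[
\mathcal F=\{\cC\cap\cG=\emptyset,\ |\cC^{+\ell}\cap\cG^*|\ge k^5\}
\]
from both sides.

Reveal $\omega^-$, $\cG$, and the bonds of $\zeta$ with no endpoint in $\cG^*$. This determines the cluster $\cC'$ of $0$ in $\Lambda\setminus\cG^*$. On $\mathcal F$ we have $\cC\cap\cG^*=\emptyset$, so that $\cC=\cC'$. There are then at least $k^5$ possible bonds of $\zeta$ between $\cC'$ and $\cG^*$, none of them revealed and all of them absent. Hence $P[\mathcal F]\le(1-\delta)^{k^5}\le e^{-k^4}$.

For the lower bound, condition on $\cC=A$, for a value $A$ compatible with $\mathcal E$. As $|A|\le\rho^d$, the set $A$ carries no mark with probability at least $\frac12$. Since $A$ contains a path from $0$ to $B_w^c$, it contains $k^{C_1+7}$ points $y_j\in B_w$ at mutual distances at least $9\rho'$. Consider the event that some marked vertex of $B(y_j,\rho)\setminus A$ is connected to $A^{+\ell}$ in $B(y_j,\rho')$ by $A$-remote bonds of $\omega^-$. The set $B(y_j,\rho)\setminus A$ has at least $\rho^d$ points, so it carries a mark with probability at least $\frac13$. By Proposition \ref{P:two} and Lemma \ref{L:remote}, whose proof is unaffected by the splitting into two layers, the event has conditional probability at least $k^{-C_1}/3$. These events are conditionally independent of each other and of the marks in $A$. Each one that occurs provides a different vertex of $A^{+\ell}\cap\cG^*$, and at least $k^5$ of them occur with probability at least $\frac12$. Thus $P[\mathcal F]\ge P_s[\mathcal E]/4$, and the claim follows.
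\end{proof}

\section{Two-arm estimates}\label{S:arms}

We consider two events, for $\ell\le w\le R/2$.
\begin{itemize}
\item[--] $\cT_x(w,R)$: there are two vertices of $B(x,w)$ which are both connected to $B(x,R)^c$, but are not connected to each other in $B(x,R)$.
\item[--] $\cT^\circ_x(w,R)$: there are two vertices of $B(x,2w)\setminus B(x,w)$ which are both connected to $B(x,R)^c$ in $B(x,w)^c$, but are not connected to each other in $B(x,R)\setminus B(x,w)$.
\end{itemize}
The second event does not involve the bonds that touch $B(x,w)$. Both will be compared with the derivative of
\[
\Psi_R(s)=E_s[f_R],\qquad f_R=|B_{R/2}|^{-2}\sum_{\cC\text{ cluster in }B_{R/2}}|\cC|^2 .
\]
The function $f_R$ is increasing and takes values in $[0,1]$.

\begin{proposition}\label{P:arms}
There is $C_3\ge C_2$ with the following property. Suppose that $4\delta\le s\le6\delta$, $k^{C_3}\le w$, $k^{C_3}w\le R\le n^{1/3}$ and $\Psi_R'(s)\le k^3$. Then, for $1\le K\le R/w$,
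\begin{align}
P_s[\cT_0(w,R)]&\le k^{C_3}(w/R)^d,\label{arm1}\\
P_s[\cT^\circ_0(w,R)]\cdot P_s[B_w\nlr B_{Kw}^c]&\le k^{C_3}(Kw/R)^d.\label{arm2}
\end{align}
\end{proposition}

\begin{proof}
Write $f=f_R$, $\Lambda=B_{R/2}$ and $\lambda=k^{-dC_2}$. By \eqref{deriv}, $I(f)\le Ck^4$. Let $\mathcal D$ be the event that, for $v\in\{w,R/32\}$ and every $y\in\Lambda$ connected to $B(y,v)^c$, one has $|\cC_{B(y,2v)}(y)|\ge\lambda v^d$. By Proposition \ref{P:dense} and \eqref{H},
\[
P_s[\mathcal D^c]\le Cn^de^{-k^3}\le(w/R)^d .
\]

For $x\in B_{R/4}$, let $\cT'_x$ be the event that two vertices of $B(x,2w)$ are connected to $B(x,R)^c$ and lie in different clusters of $\Lambda$. It contains $\cT_x(w,R)$, because $\Lambda\subset B(x,R)$. On $\cT'_x\cap\mathcal D$, each of the two clusters has at least $\lambda w^d$ vertices in $B(x,4w)$ and at least $c\lambda R^d$ vertices in all. So there are at least $\lambda^2w^{2d}$ pairs $y,y'\in B(x,4w)$ for which $f^{\{y,y'\}}-f\ge c\lambda^2$.

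For any $y,y'\in B(x,4w)$, apply Lemma \ref{L:force} i) with $f^+=f^{\{y,y'\}}$ and
\[
G=\{y\lr y'\text{ in }B(y,8k^{C_1}w)\}.
\]
This box lies in $\Lambda$ if $C_3$ is large, so $f^+=f$ on $G$. The event $G$ has probability at least $k^{-C_1}$ by Proposition \ref{P:two}, and depends on the coordinates in $U_x=B(x,20k^{C_1}w)$. Summing over $y,y'$ gives
\[
P_s[\cT'_x\cap\mathcal D]\le k^CI_{U_x}(f).
\]
Each coordinate belongs to $U_x$ for at most $k^Cw^d$ values of $x$. Therefore
\begin{equation}\label{avg}
\frac1{|B_{R/4}|}\sum_{x\in B_{R/4}}P_s[\cT'_x]\le k^C(w/R)^d,
\end{equation}
and \eqref{arm1} follows by translation invariance.

We turn to \eqref{arm2}. Let $f^-$ be the value of $f$ after deleting all bonds with an endpoint in $B(x,w)$. On $\cT^\circ_x(w,R)\cap\mathcal D\setminus\cT'_x$, the two vertices in the definition of $\cT^\circ_x$ are connected in $\Lambda$, but not in $\Lambda\setminus B(x,w)$. Follow either arm to its first vertex $y$ with $|y-x|\ge R/8$. Then $B(y,R/16)\subset\Lambda\setminus B(x,w)$, and $y$ is connected to $B(y,R/32)^c$. So both vertices have clusters of size at least $c\lambda R^d$ in $\Lambda\setminus B(x,w)$, whence $f-f^-\ge c\lambda^2$.

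Apply Lemma \ref{L:force} ii) with $G=\{B(x,w)\nlr B(x,Kw)^c\}$, which depends on the coordinates in $B(x,2Kw)$. On $G$, all clusters meeting $B(x,w)$ lie in $B(x,Kw)$, so $f-f^-\le C(Kw/R)^{2d}$. This yields
\[
c\lambda^2\,P_s[\cT^\circ_x(w,R)\cap\mathcal D\setminus\cT'_x]\cdot P_s[G]\le I_{B(x,2Kw)}(f)+C(Kw/R)^{2d}.
\]
Averaging over $x\in B_{R/4}$ and using \eqref{avg} gives \eqref{arm2}.
\end{proof}

\section{A sharp threshold and a finite-size criterion}\label{S:crit}

We first show how estimates on $\cT^\circ$ at several scales improve the Poincar\'e inequality.

\begin{lemma}\label{L:spec} $(K\ge2,\ w_0\ge2\ell\text{ and }J\ge1\text{ integers},\ w_{j+1}=40dK^2w_j)$

\noindent Suppose that
\begin{equation}\label{quarter}
P_s[\cT^\circ_0(2w_j,2K^2w_j)]\le1/4,\qquad\text{for }0\le j<J.
\end{equation}
For integers $0\le a<b-8w_J$, let $f=1\{B_a\lr B_b^c\}$, $F=E_s[f]$ and $F^+=P_s[B_{a+2w_J}\lr B_{b-2w_J}^c]$. Then
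\begin{equation}\label{poinc}
F(1-F)\le(3/4)^JI(f)+F^+-F .
\end{equation}
\end{lemma}

\begin{proof}
Let $f=\sum_Sf_S$ be the orthogonal (Hoeffding) decomposition of $f$ over the subsets $S$ of the coordinates. Define a measure on such subsets by $\nu(S)=E[f_S^2]$. Then $\nu(S\ne\emptyset)=F(1-F)$. For $U\subset V\subset\Z^d$,
\begin{align}
\nu(S\cap U\ne\emptyset)&=\tfrac12E\big[(f-f^{(U)})^2\big]\le I_U(f),\label{nu1}\\
\nu(\emptyset\ne S\cap V\subset U)&=\tfrac12E\big[E[f-f^{(U)}\,|\,\mathcal H]^2\big],\label{nu2}
\end{align}
where $\mathcal H$ is generated by the coordinates outside $V\setminus U$ and the resampled ones.

We construct nested partitions of $\Z^d$ into cubes of side $w_j$, $0\le j\le J$, starting from any grid for $j=0$. Call a cube \emph{free} if it is disjoint from $B_a\cup B_b^c$, and let
\[
\sigma_j=\sum_{Q\text{ free, of level }j}\nu(S\cap Q\ne\emptyset).
\]
By \eqref{nu1}, $\sigma_0\le I(f)$. We show that the partition of level $j+1$ can be chosen so that $\sigma_{j+1}\le\frac34\sigma_j$.

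Let $w=2w_j$ and $R=K^2w$. Fix a vertex $x(Q')$ in each cube $Q'$ of level $j$. Call $Q'$ \emph{central} if its parent contains $B(x(Q'),R+\ell)$. There are $(40dK^2)^d$ ways to group the cubes into a grid of parents. A given cube fails to be central for a fraction at most $2d(2K^2+1)/(40dK^2)\le\frac15$ of them. We may thus choose the grid so that non-central cubes contribute at most $\sigma_j/5$ to $\sigma_j$.

Let $Q$ be a free cube of level $j+1$, $Q'$ a central child, and $x=x(Q')$. By \eqref{local}, resampling $Q'$ only changes bonds with both endpoints in $B(x,w)$. If it changes $f$, then $B_a$ and $B_b^c$ are both connected to $B(x,w+\ell)$ in $B(x,w)^c$, but not to each other. So $\cT^\circ_x(w,R)$ occurs. This event depends only on coordinates in $Q\setminus Q'$, so it is independent of $\mathcal H$ in \eqref{nu2}, taken with $U=Q'$ and $V=Q$. The conditional Cauchy--Schwarz inequality and \eqref{quarter} give
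\[
\nu(\emptyset\ne S\cap Q\subset Q')\le P_s[\cT^\circ_x(w,R)]\;\nu(S\cap Q'\ne\emptyset)\le\tfrac14\,\nu(S\cap Q'\ne\emptyset).
\]
A set which meets $Q$ meets either one child or at least two. Hence
\[
1\{S\cap Q\ne\emptyset\}\le\frac12\sum_{Q'\subset Q}\Big(1\{S\cap Q'\ne\emptyset\}+1\{\emptyset\ne S\cap Q\subset Q'\}\Big).
\]
Children of free cubes are free, so $\sigma_{j+1}\le\frac12(1+\frac15+\frac14)\sigma_j\le\frac34\sigma_j$.

Finally, let $U$ be the union of the cubes of level $J$ that are not free. Then $F(1-F)\le\sigma_J+\nu(S\cap U\ne\emptyset)$. By \eqref{local}, the indicator $f^+$ of $\{B_{a+2w_J}\lr B^c_{b-2w_J}\}$ does not depend on the coordinates in $U$. It dominates both $f$ and $f^{(U)}$. So \eqref{nu1} gives
\[
\nu(S\cap U\ne\emptyset)\le\tfrac12E[(f^+-f)+(f^+-f^{(U)})]=F^+-F,
\]
and \eqref{poinc} follows.
\end{proof}

Given integers $w$ and $K$, we call a vertex $x$ \emph{fine} if $B(x,w)\lr B(x,Kw)^c$ and $\cT_x(2w,Kw/2)$ does not occur. The next theorem is the finite-size criterion.

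\begin{theorem}\label{T:crit} $(K=k^{C_3+1})$

\noindent There is $C_4$ such that, if \eqref{H} holds and $n\ge\exp(C_4\log^2k)$, then for some $s\le6\delta$ and some integer $w$ with $k^{C_3}\le w\le n/K$,
\begin{equation}\label{fine}
P_s[0\text{ is not fine}]\le2K^{-2}.
\end{equation}
\end{theorem}

\begin{proof}
Let $w_0=k^{C_3}$, $w_{j+1}=40dK^2w_j$, $J=\lceil20\log k\rceil$ and $\bar w=2kw_J$. We choose $C_4$ so that $K^2\bar w\le n^{1/3}$. We claim that
\begin{equation}\label{exist}
P_{5\delta}[B_w\nlr B_{Kw}^c]\le K^{-2}\qquad\text{for some }w\in\{2w_0,\dots,2w_{J-1},\bar w\}.
\end{equation}
This implies the theorem. Indeed, for this $w$ there is $s\in[5\delta,6\delta]$ with $\Psi'_{Kw/2}(s)\le k$. Then \eqref{arm1} bounds the probability of $\cT_0(2w,Kw/2)$ by $k^{C_3}(4/K)^d\le K^{-2}$, as $d\ge3$.

Suppose that \eqref{exist} is false. For $0\le i\le k$ and $s\in[4\delta,5\delta]$, let
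\[
F_i(s)=P_s\big[B_{2iw_J}\lr B^c_{(K+1)\bar w-2iw_J}\big],\qquad\Lambda_i(s)=\log\frac{F_i(s)}{1-F_i(s)}.
\]
These are non-decreasing in $i$ and $s$. Lemma \ref{L:arm} gives $F_i(s)\ge\theta$. The failure of \eqref{exist} at $\bar w$ gives $F_i(s)\le F_k(5\delta)\le1-K^{-2}$. So $|\Lambda_i(s)|\le C\log k$. Choose $s$ uniformly in $[4\delta,5\delta]$ and $i$ uniformly in $\{0,\dots,k-1\}$. By Markov's inequality, some pair $(s,i)$ satisfies
\begin{equation}\label{three}
\sum_{j<J}\Psi'_{2K^2w_j}(s)\le k^3,\qquad\Lambda_i'(s)\le k^2,\qquad\Lambda_{i+1}(s)-\Lambda_i(s)\le\tfrac14 .
\end{equation}
Since \eqref{exist} fails at $2w_j$ and $s\le5\delta$, the bound \eqref{arm2} yields
\[
P_s[\cT^\circ_0(2w_j,2K^2w_j)]\le k^{C_3}K^{2-d}\le1/k,\qquad\text{for all }j<J.
\]
Thus Lemma \ref{L:spec} applies, with $F=F_i(s)$ and $F^+=F_{i+1}(s)$. By \eqref{deriv} and \eqref{three},
\[
I(f)\le Ck\,F(1-F)\Lambda_i'(s)\le k^4F(1-F),\qquad F^+-F\le(e^{1/4}-1)F(1-F).
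\]
As $(3/4)^J\le k^{-5}$, \eqref{poinc} becomes $1\le k^{-1}+e^{1/4}-1$. This is false, which proves \eqref{exist}.
\end{proof}

\section{The near-critical free field}\label{S:GFF}

It remains to remove the long bonds and to restore $\varphi-\varphi^r$. We begin with the former.

\begin{lemma}\label{L:remove}
There is $C_5$ such that, under \eqref{H}, for all $h'\le h$, $t\le\frac12$, finite $D$ and $S,T\subset\Z^d$,
\begin{equation}
P_{h',t}[S\lr T\text{ in }D]\le P_{h'-\ell^{C_5}t,\,0}[S\lr T\text{ in }D^{+2\ell}].
\end{equation}
\end{lemma}

\begin{proof}
We first observe that $P_{h,0}[0\lr B_\ell^c]\ge c\ell^{-d}$. Otherwise \eqref{peierls} would apply to the set of $y\in\ell\Z^d$ such that some $x\in B(y,\ell)$ is connected to $B(x,\ell)^c$. It would give $P_{h,0}[0\lr B_n^c]\le e^{-n/\ell}$, contrary to \eqref{H}.

In particular a given short bond is present with probability at least $c\ell^{-d}$. Also, for each $0\le a\le\ell$, some $v$ with $v_1=a$ satisfies $P_{h,0}[0\lr v\text{ in }B_\ell]\ge c\ell^{-2d}$. By reflection, $0$ is then connected to $2ae_1$ in $B_\ell\cup B(2ae_1,\ell)$ with probability at least $c\ell^{-4d}$. Combining at most $d$ such steps and $d$ single bonds, we find that
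\[
G_{xy}=\{x\lr y\text{ by short bonds in }B(x,2\ell)\}
\]
has probability at least $\ell^{-C}$, for $|x-y|\le\ell$ and all levels below $h$.

Let $f$ be the indicator that $S$ and $T$ are connected using short bonds in $D^{+2\ell}$ and long bonds in $D$. For a long bond $b=\{x,y\}\subset D$ we have $f^b=f$ on $G_{xy}$, and $G_{xy}$ depends only on the Gaussian coordinates in $B(x,3\ell)$. Lemmas \ref{L:force} i) and \ref{L:russo} give, at all levels below $h$,
\[
\partial_tE[f]\le\ell^CI_W(f)\le-\ell^{C_5}\partial_hE[f].
\]
Hence $E_{h'-\ell^{C_5}u,\,t-u}[f]$ is non-decreasing in $u\in[0,t]$.
\end{proof}

We now choose the parameters. For small $\eps>0$, let
\begin{equation}\label{param}
r=\lceil\eps^{-6}\rceil,\qquad k=\lceil12\,\ell^{C_5}/\eps\rceil,\qquad n=\lceil\exp(C_4\log^2k)\rceil .
\end{equation}
The first two conditions of \eqref{H} then hold, and $n\le\exp(C\log^2(1/\eps))$. Given $L$, we call a site $z\in L\Z^d$ \emph{calm} if $|\varphi-\varphi^r|\le\eps$ on $B(z,3L)$.

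\begin{lemma}\label{L:renorm} $(\eps\le c,\ L\text{ an integer},\ r^3\le L\le n)$

\noindent Let $\cZ\subset L\Z^d$ be a random set such that each event $\{z\in\cZ\}$ depends only on the coordinates in $B(z,4L)$ and has probability at most $\eta/(2\cdot3^d)$. Let $\cZ^+$ be the union of $\cZ$ and the sites that are not calm. Then, for $z\in L\Z^d$ and $R\ge L^2$,
\begin{equation}\label{renorm}
\PP[\cZ^+\text{ contains a $*$-path from $z$ to }B(z,R)^c]\le\exp(-R^{1/20}).
\end{equation}
\end{lemma}

\begin{proof}
Let $L_m=L^{2^m}$, $\chi^0=\varphi^{L}-\varphi^r$, and $\chi^m=\varphi^{L_m}-\varphi^{L_{m-1}}$ for $m\ge1$. Let $\cZ_m$ be the union of $\cZ$ and the sites $z$ such that $\max_{B(z,3L)}|\chi^i|>2^{-i-1}\eps$ for some $i\le m$. Then $\cZ^+\subset\cZ_\infty=\bigcup_m\cZ_m$. The event $\{z\in\cZ_m\}$ depends on variables located in $B(z,4L_m)$. By \eqref{tail}, \eqref{param} and $\eps^2\ge L^{-1/9}$, for small $\eps$,
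\begin{align*}
\PP[z\in\cZ_0]&\le\eta/(2\cdot3^d)+Cn^de^{-c/\eps}\le3^{-d}\eta,\\
\PP[z\in\cZ_\infty\setminus\cZ_m]&\le\sum_{i>m}CL^d\exp\big(-c4^{-i}\eps^2L_{i-1}^{1/2}\big)\le\exp(-L_m^{1/3}).
\end{align*}
Call $y\in L_m\Z^d$ \emph{$m$-bad} if $\cZ_m$ contains a $*$-path from $B(y,L_m)$ to $B(y,2L_m)^c$. This depends on variables located in $B(y,7L_m)$. We show by induction that it has probability at most $\eta$. For $m=0$ this follows from the first estimate.

Assume it for $m$, and let $L_m^2\le R\le L_m^4$. A $*$-path in $\cZ_m$ from $z$ to $B(z,R)^c$ produces a $*$-path of $m$-bad sites in $L_m\Z^d$, which starts at a given site and covers a distance at least $R/2$. By \eqref{peierls} and the second estimate, $\cZ_\infty$ contains a $*$-path from $z$ to $B(z,R)^c$ with probability at most
\[
e^{-R/L_m}+R^d\exp(-L_m^{1/3})\le\exp(-R^{1/20}).
\]
Taking $R=L_{m+1}$ and summing over the starting point completes the induction. The last display then gives \eqref{renorm} for all $R\ge L^2$.
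\end{proof}

\begin{theorem}\label{T:main} $(d\ge3)$

\noindent There is $C_0$ such that, with $\xi$ as in \eqref{xi}, the bounds \eqref{sub} and \eqref{super} hold for all $0<\eps\le\frac12$ and $R\ge\xi(\eps)$.
\end{theorem}

\begin{proof}
Let $\eps$ be small, choose $r,k,n$ as in \eqref{param}, and let $R\ge4n^2$. For an arbitrary level $h$, we distinguish two cases.

\medskip
\noindent\emph{Case A: $P_{h,0}[0\lr B_n^c]<n^{-d-1}$.} Take $L=n$. Let $\cZ$ be the set of $z\in n\Z^d$ such that $\{\varphi^r\ge h\}$ connects $B(z,n)$ to $B(z,2n)^c$. Each site belongs to $\cZ$ with probability at most $C/n$. Suppose that $E^{\ge h+\eps}$ contains a path from $0$ to $B_R^c$. Every calm site within distance $n$ of this path lies in $\cZ$. So $\cZ^+$ contains a $*$-path from $0$ to $B_{R/2}^c$, and Lemma \ref{L:renorm} gives
\begin{equation}\label{A}
\PP[0\lr B_R^c\text{ in }E^{\ge h+\eps}]\le\exp(-R^{1/30}).
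\end{equation}
In particular $h+\eps\ge h_*$.

\medskip
\noindent\emph{Case B: $P_{h,0}[0\lr B_n^c]\ge n^{-d-1}$.} Now \eqref{H} holds. Let $s,w,K$ be given by Theorem \ref{T:crit}, put $L=Kw$, and consider the auxiliary graph under $P_s$. Suppose that $x,x'$ are neighbors in $w\Z^d$ and both are fine. Any vertex of $B(x,w)$ connected to $B(x,L)^c$ is then connected, in $B(x,L/2)$, to any vertex of $B(x',w)$ connected to $B(x',L)^c$. This is because $\cT_x(2w,L/2)$ does not occur.

Let $\mathbb L=L\Z^2\times\{0\}^{d-2}$. Let $\cZ$ be the set of $z\in\mathbb L$ such that one of the points $z+iwe_1$, $z+iwe_2$, with $|i|\le K$, is not fine. By \eqref{fine}, each site belongs to $\cZ$ with probability at most $C/K$, so Lemma \ref{L:renorm} applies. If no infinite nearest-neighbor path of $\mathbb L\setminus\cZ^+$ starts in $B_{R/2}$, then by planar duality $\cZ^+$ contains a $*$-circuit in $\mathbb L$ around $B_{R/3}$. This has probability at most
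\[
\sum_{m\ge R/3}\exp(-m^{1/20})\le\exp(-R^{1/30}).
\]
If such a path exists, the auxiliary graph connects $B_R$ to infinity in
\[
D=\bigcup_{z\in\mathbb L,\ z\text{ calm}}B(z,2L).
\]
The set $D$ depends only on $\varphi-\varphi^r$, which is independent of the auxiliary graph. Condition on it and apply Lemma \ref{L:remove} to $B_R$, $B_{R'}^c$ and $D\cap B_{R'+\ell}$, for $R'>R$. By \eqref{param}, $s(1+\ell^{C_5})\le\eps$. So, with probability at least $1-\exp(-R^{1/30})$, the set $\{\varphi^r\ge h-\eps\}\cap D^{+2\ell}$ connects $B_R$ to $B_{R'}^c$. On $D^{+2\ell}$ we have $\varphi\ge\varphi^r-\eps$, and $D^{+2\ell}\subset\mathbb S_{3n}$. Letting $R'\to\infty$, we obtain
\begin{equation}\label{B}
\PP[B_R\lr\infty\text{ in }E^{\ge h-2\eps}\cap\mathbb S_{3n}]\ge1-\exp(-R^{1/30}).
\end{equation}
In particular $h-2\eps\le h_*$.

\medskip
Case B is impossible for $h=h_*+3\eps$, so \eqref{A} holds for $E^{\ge h_*+4\eps}$. Case A is impossible for $h=h_*-2\eps$, so \eqref{B} holds for $E^{\ge h_*-4\eps}$. Since $4n^2\le\exp(C\log^2(1/\eps))$, this proves the theorem for small $\eps$, after replacing $\eps$ by $\eps/4$. The remaining values of $\eps$ follow by monotonicity, on increasing $C_0$.
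\end{proof}

We close with a consequence for the model of \cite{R}. Let $(L_{x,u})_{x\in\Z^d}$ be the occupation times of continuous-time random interlacements at level $u>0$. For $\alpha\ge0$, let $\mathcal I^{u,\alpha}=\{x;\ L_{x,u}>\alpha\}$ and $\mathcal V^{u,\alpha}=\Z^d\setminus\mathcal I^{u,\alpha}$.

\begin{corollary}\label{C:RI} $(u>0,\ \alpha\ge0,\ 0<\eps\le\frac12,\ R\ge\xi(\eps))$

\noindent If $\sqrt{2\alpha}\ge\sqrt{2u}+h_*+\eps$, then \eqref{sub} holds with $\mathcal I^{u,\alpha}$ in place of $E^{\ge h_*+\eps}$. If $\sqrt{2\alpha}\ge\sqrt{2u}-h_*+\eps$, then \eqref{super} holds with $\mathcal V^{u,\alpha}$ in place of $E^{\ge h_*-\eps}$.
\end{corollary}

\begin{proof}
The isomorphism theorem on the cable system, see \cite{L} and \cite{S}, provides a coupling in which $\sqrt{2L_{x,u}}\le\max(\varphi_x+\sqrt{2u},0)$ for all $x$. Then $\mathcal I^{u,\alpha}\subset\{\varphi\ge\sqrt{2\alpha}-\sqrt{2u}\}$ and $\mathcal V^{u,\alpha}\supset\{-\varphi\ge\sqrt{2u}-\sqrt{2\alpha}\}$. Apply Theorem \ref{T:main} to $\varphi$ and to $-\varphi$.
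\end{proof}

\begin{remark}
1) The square in \eqref{xi} arises because each of the $C\log k$ annuli in Theorem \ref{T:crit} has aspect ratio $k^C$. A power law would follow from \eqref{quarter} in annuli of bounded aspect ratio. This is not expected in high dimensions, where a different source of gain would be needed.

\medskip
\noindent 2) Below $h_*$, our estimates concern disconnection and slabs. We do not obtain a quantitative version of the bound of \cite{DGRS} on the radius of finite clusters, because Lemma \ref{L:remove} only transfers monotone events.

\medskip
\noindent 3) Corollary \ref{C:RI} does not reach the critical curves of \cite{R}. Sections \ref{S:conn}--\ref{S:crit} use very little that is Gaussian. The main obstacle to treating those curves in the same way is the lack of a finite-range approximation of interlacements with polynomially small sprinkling. \hfill$\square$
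\end{remark}

\end{document}
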